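# Low Rank Approximations of Symmetric Polynomials and Deterministic Estimation of Permanents and Hafnians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present a deterministic algorithm that approximates the permanent of an arbitrary $n\times n$ complex matrix $A$ within an additive error $\epsilon\|A\|^n$ in time polynomial in $n$ and $\epsilon^{-1}$. This derandomizes an algorithm of Gurvits and answers a question of Aaronson, Arkhipov, and Hance. The same result holds for the hafnian of a $2n\times 2n$ complex symmetric matrix with zero diagonal. We prove that the hafnian decays exponentially with the distance from the matrix to a perfect matching, which also confirms a conjecture of Berkowitz and Devlin on permanents. Near a perfect matching, we express the hafnian through scalar products with elementary symmetric polynomials and approximate those coefficient-wise by sums of powers of linear forms.

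*Key words:* permanent, hafnian, derandomization, symmetric functions, linear optics.

## 1. Introduction and main results

**(1.1) Permanents.** The permanent of an $n\times n$ complex matrix $A=(a_{ij})$ satisfies $|\operatorname{per}A|\le\|A\|^n$, where $\|A\|$ is the operator norm. Gurvits [Gu05] showed that $\operatorname{per}A$ is the expectation of an easily computable random variable of absolute value at most $\|A\|^n$. Hence $O(\epsilon^{-2})$ samples approximate it within $\epsilon\|A\|^n$. Transition amplitudes in linear optics are permanents, and this algorithm is a basic classical tool for estimating them, see [AA13].

Aaronson and Arkhipov [AA13] asked whether the algorithm can be derandomized. Aaronson and Hance [AH14] did so for matrices with non-negative entries, using small-bias sample spaces, and left the general case open. Their argument does not extend to entries of varying sign or phase, which is the case that arises in optics.

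In this paper, we solve the problem for all matrices. Inputs have rational real and imaginary parts, and all running times are also polynomial in the bit size of the input.

**(1.2) Theorem.** *There is a deterministic algorithm which, given an $n\times n$ complex matrix $A$ and $0<\epsilon<1$, computes $\operatorname{per}A$ within an additive error $\epsilon\|A\|^n$ in time polynomial in $n$ and $\epsilon^{-1}$.*

**(1.3) Hafnians.** The *hafnian* $\operatorname{haf}A$ of a $2n\times2n$ symmetric matrix is the sum of the products $a_{i_1j_1}\cdots a_{i_nj_n}$ over all partitions of $\{1,\dots,2n\}$ into pairs $\{i_k,j_k\}$. For a square matrix $B$, we have
$$\operatorname{haf}\begin{pmatrix}0&B\\B^T&0\end{pmatrix}=\operatorname{per}B,\tag{1.3.1}$$
and the block matrix has the same norm as $B$.

The direct analogue of Gurvits's estimator for hafnians is bounded only by $(n^n/n!)\|A\|^n$, which loses an exponential factor, cf. [O+24]. We are not aware of even a randomized algorithm with the following guarantee, which implies Theorem 1.2 by (1.3.1).

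**(1.4) Theorem.** *There is a deterministic algorithm which, given a $2n\times2n$ complex symmetric matrix $A$ with zero diagonal and $0<\epsilon<1$, computes $\operatorname{haf}A$ within an additive error $\epsilon\|A\|^n$ in time polynomial in $n$ and $\epsilon^{-1}$.*

The hafnian does not depend on the diagonal. Thus for a general symmetric matrix, our error is measured by the norm of the off-diagonal part. The degree of the polynomial is a large absolute constant, which we do not optimize. We prove Theorem 1.4 in Section 6.

**(1.5) Symmetric polynomials.** The algorithm rests on an idea that Barvinok [Ba05] used to count contingency tables. One writes the desired quantity as a scalar product involving symmetric polynomials, represents each symmetric polynomial as the expected power of a random linear form, and replaces the expectation by a short average that is accurate coefficient-wise. Related approximations are used to count subgraphs [AG09], [Pr19].

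Let $e_k$ be the elementary symmetric polynomial of degree $k$ in $x_1,\dots,x_n$, and let $\langle\cdot,\cdot\rangle$ be the scalar product of Section 2. In [Ba05], the degree and the accuracy are fixed. We need a version in which the degree grows and the error is exponentially small in the degree.

**(1.6) Theorem.** *Given positive integers $n,m$ and $0<\delta<1$, one can construct, deterministically and in time polynomial in $n$, $2^m$ and $\delta^{-1}$, linear forms $\ell_1,\dots,\ell_N$ on $\mathbb C^n$ with the following properties. Their coefficients do not exceed $8$ in absolute value, and for every $k\le m$ the polynomial*
$$\tilde e_k=\frac1{k!\,N}\sum_{j=1}^N\ell_j^k$$
*satisfies $|\langle\tilde e_k-e_k,\mathbf x^\alpha\rangle|\le\delta$ for all monomials $\mathbf x^\alpha$ of degree $k$.*

We prove Theorem 1.6 in Section 3.

In counting problems, the other polynomial in the scalar product has non-negative coefficients. Ours has complex coefficients, so we must bound the sum of their absolute values. For a power series $f$, we denote this sum by $|f|_1$.

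Let us write $i'=i+n$ and $(i')'=i$ for $i=1,\dots,n$. Let $M(\mathbf x)$ be the $2n\times2n$ matrix with $x_i$ in positions $(i,i')$ and $(i',i)$ and zeros elsewhere, and let $M=M(1,\dots,1)$. For a symmetric matrix $E$ with Frobenius norm $\|E\|_F$, we define
$$G_E(\mathbf x)=\det\bigl(I-M(\mathbf x)E\bigr)^{-1/2}\quad\text{and}\quad\sigma(E)=\sum_{i=1}^n|E_{ii'}|+\|E\|_F^2 .$$

**(1.7) Theorem.** *If $E$ is a complex symmetric matrix with $\|E\|\le1/2$, then $|G_E|_1\le e^{2\sigma(E)}$.*

We prove Theorem 1.7 in Section 4 and deduce an algorithm for $\operatorname{haf}(M+E)$ when $\|E\|$ is small and $\sigma(E)$ is logarithmic.

**(1.8) Matrices with large hafnians.** With derandomization in mind, Aaronson and Nguyen [AN16] asked which matrices of norm at most 1 have non-negligible permanents. Let us define the *defect* of such a matrix by
$$d(A)=\sum_i\Bigl(1-\max_j|a_{ij}|\Bigr).$$
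Berkowitz and Devlin [BD18] proved that $|\operatorname{per}A|\le2\exp\{-c\,d(A)^2/n\}$ for an absolute constant $c>0$, and conjectured an exponent linear in $d(A)$. Their bound allows a permanent of $1/n$ when the defect is about $\sqrt{n\log n}$, which is too large for our purpose.

**(1.9) Theorem.** *There is an absolute constant $c>0$ such that*
$$|\operatorname{haf}A|\le e^{-c\,d(A)}$$
*for every complex symmetric matrix $A$ of even order with zero diagonal and $\|A\|\le1$.*

By (1.3.1), the same bound holds for the permanent of every square matrix of norm at most 1. The matrices $(1-s)M$ with $0<s<1/2$ show that the bound is optimal up to the value of $c$. We prove Theorem 1.9 in Section 5.

**(1.10) Repeated rows.** Theorem 1.2 also yields all amplitudes of a linear optical network with one photon in each of $n$ input modes.

**(1.11) Corollary.** *Let $U$ be an $m\times n$ complex matrix with $\|U\|\le1$, let $r_1+\dots+r_m=n$ be non-negative integers, and let $U_r$ be obtained by repeating the $i$-th row of $U$ exactly $r_i$ times. Then $\operatorname{per}U_r/\sqrt{r_1!\cdots r_m!}$ can be computed within an additive error $\epsilon$ deterministically, in time polynomial in $m$, $n$ and $\epsilon^{-1}$.*

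## 2. Preliminaries: the scalar product and Gaussian series

As in [Ba05], we let
$$\langle\mathbf x^\alpha,\mathbf x^\beta\rangle=\begin{cases}\alpha!=\alpha_1!\cdots\alpha_n!&\text{if }\alpha=\beta,\\0&\text{otherwise,}\end{cases}$$
and extend this bilinearly over $\mathbb C$. Let $f$ be homogeneous of degree $k$. Then $\langle e_k,f\rangle$ is the sum of the coefficients of the square-free monomials of $f$, and
$$\bigl\langle(\xi_1x_1+\dots+\xi_nx_n)^k,\ f\bigr\rangle=k!\,f(\xi_1,\dots,\xi_n).$$
We also note that $|fg|_1\le|f|_1|g|_1$.

**(2.1) The Wick formula.** If $Z_1,\dots,Z_{2n}$ are centered, jointly Gaussian complex random variables, then
$$\mathbf E\,Z_1\cdots Z_{2n}=\operatorname{haf}\bigl(\mathbf E\,Z_iZ_j\bigr),$$
see [Ja97].

For a symmetric matrix $E$, let $g_E(\mathbf u)=\exp\{\mathbf u^TE\mathbf u/2\}$. As power series in the entries of symmetric matrices $K$ and $E$,
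$$\langle g_K,g_E\rangle=\det(I-KE)^{-1/2}.\tag{2.1.1}$$
Indeed, for real positive definite $K$ and small $E$, both sides equal the expectation of $g_E$ in the Gaussian measure with covariance $K$. In each degree this is a polynomial identity, so it holds in general.

Let us write $g_E=\sum_\beta\gamma_\beta\mathbf u^\beta/\sqrt{\beta!}$. Taking $K=\overline E$, we get
$$\sum_\beta|\gamma_\beta|^2=\det(I-E^*E)^{-1/2}\quad\text{provided}\quad\|E\|<1.\tag{2.1.2}$$

The following is a form of the master theorem for hafnians, cf. [B+19], [K+22].

**(2.2) Lemma.** *Let $G_{E,k}$ be the homogeneous component of degree $k$ of $G_E$. Then*
$$\operatorname{haf}(M+E)=\sum_{k\ge0}\langle e_k,G_{E,k}\rangle .$$

*Proof.* By (2.1.1), $G_E=\langle\exp\{\sum_ix_iu_iu_{i'}\},\,g_E\rangle$, where the scalar product is taken in $\mathbf u$. Hence the coefficient of $\prod_{i\in S}x_i$ in $G_E$ is the coefficient of $\prod_{i\in S}u_iu_{i'}$ in $g_E$. This is the hafnian of the submatrix of $E$ on $\{i,i':i\in S\}$. Summing over all $S\subset\{1,\dots,n\}$ gives the expansion of $\operatorname{haf}(M+E)$, in which the pairs outside $S$ are those taken from $M$. ∎

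## 3. Low rank approximations of elementary symmetric polynomials

In [Ba05], linear forms with exponential coefficients, whose moments are $1!,2!,3!,\dots$, produce the complete symmetric polynomials. To produce $e_k$ we need the moments $1,0,0,\dots$. We obtain them from a function on the unit circle.

**(3.1) Lemma.** *Let $c_0=c_1=1$, let $c_j=(1-j)^{j-1}/j!$ for $j\ge2$, and let*
$$\xi(z)=\sum_{j=0}^mc_j\Bigl(\frac z6\Bigr)^{j-1}.$$
*Then $|\xi|_1\le8$. The constant term of $\xi^p$ is $1$ for $p=0,1$ and is $0$ for $2\le p\le m$.*

*Proof.* For $j\ge1$ we have $|c_j|\le e^{j-1}$, so $|\xi|_1\le6+(1-e/6)^{-1}\le8$.

Let $s=s(w)$ be the power series inverse to $w=se^s$. By Lagrange inversion, $w/s=e^s=\sum_{j\ge0}c_jw^j$. For $p\le m$, the coefficient of $w^p$ in $(w/s)^p$ involves only $c_0,\dots,c_m$, and hence equals the constant term of $\xi^p$. This coefficient is
$$\operatorname*{res}_{w=0}\ s^{-p}\,\frac{dw}w=\operatorname*{res}_{s=0}\ s^{-p}(1+s)\,\frac{ds}s,$$
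which is the coefficient of $s^p$ in $1+s$. ∎

*Proof of Theorem 1.6.* We use the powering construction of small-bias spaces [A+92]. Let us choose a prime $q$ between $n8^m/\delta$ and $4n8^m/\delta$, and let $\omega=e^{2\pi\sqrt{-1}/q}$. To each of the $N=q^2$ pairs $(a,b)$ of residues modulo $q$ we assign the form
$$\ell_{a,b}(\mathbf x)=\sum_{i=1}^n\xi(z_i)\,x_i,\quad\text{where}\quad z_i=\omega^{\,b a^i}.$$
Then $\langle\tilde e_k,\mathbf x^\alpha\rangle$ is the average over $(a,b)$ of the Laurent polynomial
$$\xi(z_1)^{\alpha_1}\cdots\xi(z_n)^{\alpha_n}.$$
By Lemma 3.1, its constant term is $\langle e_k,\mathbf x^\alpha\rangle$, and the absolute values of its coefficients sum to at most $8^m$.

Let $z_1^{p_1}\cdots z_n^{p_n}$ be one of its non-constant monomials. Since $|p_i|\le m^2<q$, the polynomial $\sum_ip_ia^i$ is non-zero modulo $q$ and has at most $n$ roots. If $a$ is not a root, the average of the monomial over $b$ is 0. Hence the total error is at most $8^mn/q\le\delta$. ∎

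## 4. Hafnians near a perfect matching

Let $T$ be the $3\times3$ matrix with zero diagonal and all other entries $1/2$. Its eigenvalues are $1,-1/2,-1/2$. We define
$$D_E=\det\bigl(I-M(\mathbf x)E\bigr)\quad\text{and}\quad P_E=\det\bigl(I-(M(\mathbf x)\otimes T)(E\otimes I_3)\bigr)=D_E\,D_{-E/2}^2 .$$
The zero diagonal of $T$ allows us to bound the coefficients of $P_E$ by the Cauchy–Schwarz inequality.

**(4.1) Lemma.** *Let $E$ be symmetric and let $\|E\|\le1/2$. Then*

1. $|P_E^{-1/2}|_1\le\exp\{\|E\|_F^2\}$;
2. $|P_E|_1\le\exp\{\tfrac32\|E\|_F^2\}$.

*Proof.* Both parts use the inequality
$$\sum_{p,q,r}F_1(p,q)F_2(q,r)F_3(r,p)\le\|F_1\|_F\|F_2\|_F\|F_3\|_F\tag{4.1.1}$$
for non-negative, possibly infinite, matrices. Below, $a$ and $b$ range over $\{1,2,3\}$.

By (2.1.1),
$$P_E^{-1/2}=\Bigl\langle\exp\Bigl\{\frac12\sum_{i=1}^n\sum_{a\ne b}x_iu_{ia}u_{i'b}\Bigr\},\ \prod_ag_E(\mathbf u_a)\Bigr\rangle,$$
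where $\mathbf u_a=(u_{1a},\dots,u_{2n,a})$. The terms of the exponential are indexed by six non-negative integer $n$-vectors $\nu_{ab}$, $a\ne b$. In such a term, the exponent of $\mathbf u_a$ is the $2n$-vector
$$\beta_a=\Bigl(\sum_{b\ne a}\nu_{ab},\ \sum_{b\ne a}\nu_{ba}\Bigr).$$
Each $\nu_{ab}$ enters exactly two of the vectors $\beta_1,\beta_2,\beta_3$. Therefore, with $|\beta|$ denoting the sum of the coordinates of $\beta$,
$$|P_E^{-1/2}|_1\le\sum_\nu F_1F_2F_3,\quad\text{where}\quad F_a^2=|\gamma_{\beta_a}|^2\,\frac{2^{-|\beta_a|}\,\beta_a!}{\prod_{b\ne a}\nu_{ab}!\,\nu_{ba}!}.$$
Treating each pair $(\nu_{ab},\nu_{ba})$ as a single index, we may apply (4.1.1). By the binomial theorem, $\|F_a\|_F^2=\sum_\beta|\gamma_\beta|^2$. By (2.1.2), the sum is at most $\det(I-E^*E)^{-3/4}$. Since $-\ln(1-s)\le4s/3$ for $0\le s\le1/4$, Part (1) follows.

By the Cauchy–Binet formula,
$$P_E=\sum_{|U|=|V|}(-1)^{|U|}\det(M(\mathbf x)\otimes T)_{U,V}\ \det(E\otimes I_3)_{V,U},$$
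where $U,V\subset\{1,\dots,2n\}\times\{1,2,3\}$. Let $U_a,V_a\subset\{1,\dots,2n\}$ be the layers of $U$ and $V$. The second minor is $\pm\prod_a\det E_{V_a,U_a}$, where a non-square minor is read as 0.

A non-zero term in the expansion of the first minor is determined by six sets $S_{ab}$. Here $S_{ab}$ consists of the indices $v$ for which the entry in position $\bigl((v,a),(v',b)\bigr)$ is used. The set $U_a$ is the disjoint union of the two sets $S_{ab}$, and $V_a$ is the disjoint union of the two sets $\{v':v\in S_{ba}\}$. Hence
$$|P_E|_1\le\sum_SF_1F_2F_3,\quad\text{where}\quad F_a^2=2^{-|U_a|-|V_a|}\,|\det E_{V_a,U_a}|^2,$$
and $F_a=0$ if either union fails to be disjoint. Each pair $(U_a,V_a)$ arises in $2^{|U_a|+|V_a|}$ ways. Thus $\|F_a\|_F^2$ is the sum of the squared absolute values of all minors of $E$, which is $\det(I+E^*E)\le\exp\{\|E\|_F^2\}$. Part (2) now follows from (4.1.1). ∎

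*Proof of Theorem 1.7.* From $G_E=D_E^{-1/2}$ and $P_E=D_ED_{-E/2}^2$ we get
$$G_E=P_E^{-1/2}\cdot P_{-E/2}\cdot G_{E/4}^4 .$$
By Lemma 4.1,
$$\ln|G_E|_1\le\frac{11}8\|E\|_F^2+4\ln|G_{E/4}|_1 .$$
Iterating $p$ times, we obtain
$$\ln|G_E|_1\le\frac{11}6\|E\|_F^2+4^p\ln|G_{4^{-p}E}|_1 .$$
Next,
$$G_{sE}=\exp\Bigl\{\sum_{l\ge1}\frac{s^l}{2l}\operatorname{tr}\bigl(M(\mathbf x)E\bigr)^l\Bigr\}.$$
The term with $l=1$ is $s\sum_iE_{ii'}x_i$, and $|\operatorname{tr}(M(\mathbf x)E)^l|_1\le\|E\|_F^l$ for $l\ge2$. Hence, for a fixed $E$,
$$\ln|G_{sE}|_1\le s\sum_i|E_{ii'}|+O(s^2)\quad\text{as}\quad s\to0+.$$
Letting $p\to\infty$ completes the proof. ∎

**(4.2) Proposition.** *Given a symmetric matrix $E$ with $\|E\|\le1/4$ and $0<\delta<1$, one can compute $\operatorname{haf}(M+E)$ within $\delta$ deterministically, in time polynomial in $n$, $e^{\sigma(E)}$ and $\delta^{-1}$.*

*Proof.* Let $L=e^{8\sigma(E)}$. Applying Theorem 1.7 to $2E$, we get $|G_{E,k}|_1\le2^{-k}L$. We choose $m=\log_2(L/\delta)+O(1)$ so that the terms with $k>m$ in Lemma 2.2 contribute at most $\delta/4$.

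Let us apply Theorem 1.6 with accuracy $\delta/(8L)$. Then
$$\sum_{k\le m}\bigl|\langle\tilde e_k-e_k,G_{E,k}\rangle\bigr|\le\frac\delta{8L}\sum_k|G_{E,k}|_1\le\frac\delta4 .$$
The number $\langle\tilde e_k,G_{E,k}\rangle$ is the average of $G_{E,k}(\mathbf y)$ over the coefficient vectors $\mathbf y$ of $\ell_1,\dots,\ell_N$. Each value $G_{E,k}(\mathbf y)$ is the coefficient of $s^k$ in $\det(I-sM(\mathbf y)E)^{-1/2}$, so it is computed in polynomial time from a characteristic polynomial. Since $|y_i|\le8$ and $|G_{E,k}|_1\le L$, rounding the $y_i$ to $O(m)$ bits changes the result by at most $\delta/2$. ∎

## 5. Upper bounds for the hafnian

Let $A$ be symmetric with zero diagonal and $\|A\|\le1$. We identify $\mathbb C^{2n}$ with $(\mathbb R^2)^{2n}$ and denote the Euclidean norm by $|\cdot|$. The real linear operator $S:v\mapsto A\overline v$ is symmetric, and $\|S\|\le1$. Its $2\times2$ blocks are $|a_{ij}|O_{ij}$, where $O_{ij}=O_{ji}$ are reflections of the plane. Let
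$$\Gamma=\frac{I+S}2,\qquad R=(I-\Gamma)^{1/2},\qquad Z(t)=\Gamma^{1/2}B(t),$$
where $B$ is a standard Brownian motion in $\mathbb R^{4n}$. Then $\mathbf E\,Z_i(t)Z_j(t)=ta_{ij}$. Since $a_{ii}=0$, each $Z_i$ is a planar Brownian motion with covariance $(t/2)I_2$.

For $z\in\mathbb R^2$ and $0\le t<1$, let
$$\rho=|z|^2+1-t\quad\text{and}\quad\psi(t,z)=\tfrac12\ln\rho .$$
Then $\nabla\psi=z/\rho$ and $\Delta\psi=2(1-t)/\rho^2$, so that
$$\partial_t\psi+\tfrac14\Delta\psi+\tfrac12|\nabla\psi|^2=0 .\tag{5.0.1}$$
For $z=(z_1,\dots,z_{2n})$, we define
$$V(t,z)=\exp\Bigl\{\sum_i\psi(t,z_i)\Bigr\}\quad\text{and}\quad w(t,z)=\nabla\ln V=\bigl(\nabla\psi(t,z_i)\bigr)_{i}.$$

The next lemma is a case of the Gaussian Brascamp–Lieb inequality. The stochastic approach to such inequalities follows Lehec [Le13], and Eldan and Mikulincer [EM20] used it to prove stability estimates.

**(5.1) Lemma.** *For every $y\in\mathbb C^{2n}$, the process $V(t,y+Z(t))$ is a supermartingale on $[0,1]$. In particular,*
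$$\mathbf E\prod_i|y_i+Z_i(1)|\le\prod_i\bigl(1+|y_i|^2\bigr)^{1/2}.$$

*Proof.* The diagonal blocks of $\Gamma$ are $I_2/2$. By (5.0.1),
$$\partial_tV+\tfrac12\operatorname{tr}(\Gamma\,\nabla^2V)=\tfrac12V\bigl(w\cdot\Gamma w-|w|^2\bigr)=-\tfrac12V|Rw|^2 .\tag{5.1.1}$$
By Itô's formula, the process is a non-negative local supermartingale on $[0,1)$, and hence a supermartingale. Fatou's lemma extends this to $t=1$, where $V(1,z)=\prod_i|z_i|$. ∎

*Proof of Theorem 1.9.* By the Wick formula and Lemma 5.1,
$$|\operatorname{haf}A|\le\mathbf E\,V\bigl(\tfrac12,Z(\tfrac12)\bigr).$$
For $t\le1/2$, the map $w(t,\cdot)$ is bounded. It is also 2-Lipschitz, since the eigenvalues of $\nabla^2\psi$ do not exceed $1/\rho$ in absolute value.

By (5.1.1), $V(t,Z(t))$ is the product of $\exp\{-\frac12\int_0^t|Rw|^2\}$ and the exponential martingale of $\int_0^tw\cdot dZ$. Girsanov's theorem gives
$$|\operatorname{haf}A|\le\mathbf E\,e^{-\Phi/2},\quad\text{where}\quad\Phi=\int_0^{1/2}|Y(t)|^2\,dt,\quad Y(t)=R\,w(t,X(t)),$$
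and $X$ is the solution of
$$dX=\Gamma w(t,X)\,dt+\Gamma^{1/2}dB,\qquad X(0)=0 .$$
We show that $\Phi$ is concentrated, and then that $\mathbf E\Phi$ is at least a constant multiple of $d(A)$.

*Step 1: concentration.* Let us shift $B$ by a path $\eta$ with $\eta(0)=0$ and $\int_0^{1/2}|\eta'|^2=\lambda^2$. By Gronwall's inequality, $X(t)$ changes by at most $e\lambda/\sqrt2$ for $t\le1/2$. Hence $\sqrt\Phi$ changes by at most $3\lambda$.

Let $\mu=\mathbf E\sqrt\Phi$. For a functional with this Lipschitz property, the Gaussian Poincaré and concentration inequalities [Le96] give
$$\mathbf E\Phi-\mu^2\le9\quad\text{and}\quad\mathbf P\bigl\{\sqrt\Phi\le\mu-u\bigr\}\le e^{-u^2/18}\quad\text{for}\quad u\ge0 .$$
Taking $u=\mu/2$, we get
$$|\operatorname{haf}A|\le e^{-\mu^2/8}+e^{-\mu^2/72}\le3e^{-\mathbf E\Phi/72}.\tag{5.1.2}$$

*Step 2: the quadratic variation of $Y$.* Let $H=H(t)$ be the block diagonal matrix with blocks $H_i=\nabla^2\psi(t,X_i(t))$, so $\|H\|\le2$. Differentiating (5.0.1) in $z$ and applying Itô's formula, we get
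$$dY=RH\Gamma^{1/2}\,dB-RHR\,Y\,dt,\qquad Y(0)=0 .$$
Hence the martingale $N(t)=\int_0^tRH\Gamma^{1/2}\,dB$ satisfies $|N(t)|\le|Y(t)|+\sqrt{2\Phi}$, and so $\int_0^{1/2}|N|^2\,dt\le4\Phi$. Since $\mathbf E|N(t)|^2$ is non-decreasing,
$$\mathbf E\int_0^{1/4}\|RH\Gamma^{1/2}\|_F^2\,dt=\mathbf E\,|N(1/4)|^2\le16\,\mathbf E\Phi .$$

Let $s_i=\sum_j|a_{ij}|^2\le1$. Then
$$\begin{aligned}4\|RH\Gamma^{1/2}\|_F^2&=\operatorname{tr}H^2-\operatorname{tr}HSHS\\&=\sum_i(1-s_i)\|H_i\|_F^2+\frac12\sum_{i,j}|a_{ij}|^2\,\|H_i-O_{ij}H_jO_{ij}\|_F^2 .\end{aligned}$$
We consider the quadratic form
$$Q(h)=\sum_ih_i^2-\sum_{i,j}|a_{ij}|^2h_ih_j=\sum_i(1-s_i)h_i^2+\frac12\sum_{i,j}|a_{ij}|^2(h_i-h_j)^2$$
on $\mathbb R^{2n}$, for which $0\le Q(h)\le2|h|^2$. Let $h_i(t)=\operatorname{tr}H_i=\Delta\psi(t,X_i(t))$. Every real $2\times2$ matrix $K$ satisfies $\|K\|_F^2\ge(\operatorname{tr}K)^2/2$. Therefore $Q(h)\le8\|RH\Gamma^{1/2}\|_F^2$, and
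$$\mathbf E\int_0^{1/4}Q(h(t))\,dt\le128\,\mathbf E\Phi .$$

*Step 3: decoupling the coordinates.* Let $\tilde X$ solve $d\tilde X=w(t,\tilde X)\,dt+dZ$ with $\tilde X(0)=0$, and let $\tilde h_i(t)=\Delta\psi(t,\tilde X_i(t))$. The drift of $X$ is $w(t,X)-RY$. By Gronwall's inequality, for $t\le1/4$,
$$|X(t)-\tilde X(t)|\le e^{1/2}\int_0^{1/4}|Y|\le\sqrt\Phi .$$
For such $t$, the gradient of $\Delta\psi$ has length $8(1-t)|z|/\rho^3\le13$, so $|h-\tilde h|^2\le169\,\Phi$. From $Q(\tilde h)\le2Q(h)+4|h-\tilde h|^2$ we obtain
$$\mathbf E\int_0^{1/4}Q(\tilde h(t))\,dt\le425\,\mathbf E\Phi .\tag{5.1.3}$$

*Step 4: the lower bound.* The equation for $\tilde X_i$ involves only $Z_i$. Thus $\tilde h_i(t)=\chi_t(Z_i)$, where $\chi_t$ is a bounded functional of a planar path. It depends on neither $A$ nor $i$, and it is invariant under reflections. Let $\mu_t$ and $v_t$ be its mean and variance. For $t>0$, the point $\tilde X_i(t)$ has a positive density by Girsanov's theorem, and $\Delta\psi(t,\cdot)$ is not constant. Hence $v=\int_0^{1/4}v_t\,dt$ is a positive absolute constant.

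For $i\ne j$, the Brownian motions $O_{ij}Z_i$ and $Z_j$ have correlation $|a_{ij}|$. By Mehler's formula [Ja97], the covariance of $\chi_t(Z_i)$ and $\chi_t(Z_j)$ is $\sum_{p\ge1}|a_{ij}|^pv_{t,p}$, where $v_{t,p}$ is the variance of the component of $\chi_t$ in the $p$-th Wiener chaos. This is at most $|a_{ij}|v_t$. Consequently,
$$\mathbf E\,Q(\tilde h(t))\ge\sum_i\Bigl((1-s_i)\mu_t^2+v_t\Bigl(1-\sum_j|a_{ij}|^3\Bigr)\Bigr)\ge v_t\,d(A).$$

By (5.1.2) and (5.1.3), $|\operatorname{haf}A|\le3e^{-c\,d(A)}$ with $c=v/(72\cdot425)$. Finally, we apply this bound to the direct sum of $k$ copies of $A$, which has hafnian $(\operatorname{haf}A)^k$ and defect $k\,d(A)$. Taking $k$-th roots and letting $k\to\infty$ removes the factor 3. ∎

We also need a bound for some matrices of norm greater than 1.

**(5.2) Lemma.** *Let $A$ be as above, and let $C$ be a symmetric matrix with $\|C\|\le3/2$ and $\operatorname{rank}(C-A)\le r$. Then $|\operatorname{haf}C|\le e^{3r}$.*

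*Proof.* At most $r$ singular values of $C$ exceed 1. We write $C=U\Lambda U^T$, with $U$ unitary and $\Lambda$ non-negative diagonal (the Takagi factorization), and truncate $\Lambda$ at 1. This gives $C=K+WW^T$, where $K$ is symmetric with $\|K\|\le1$, and $W$ has $r$ columns and $\|W\|^2\le1/2$.

The matrix $K-A$ has rank at most $2r$ and norm at most 2. It has the same diagonal as $K$, so $\sum_i|K_{ii}|\le4r$.

Let $\lambda_i=(1+|K_{ii}|)^{1/2}$, and let $K_0$ be the off-diagonal part of $K$. By the Cauchy–Schwarz inequality,
$$|x^TK_0y|\le|x||y|+\sum_i|K_{ii}||x_i||y_i|\le\Bigl(\sum_i\lambda_i^2|x_i|^2\Bigr)^{1/2}\Bigl(\sum_i\lambda_i^2|y_i|^2\Bigr)^{1/2}.$$
Thus the matrix with entries $(K_0)_{ij}/(\lambda_i\lambda_j)$ has zero diagonal and norm at most 1. Let $Z$ be the process associated with it, and let $g$ be an independent standard Gaussian vector in $\mathbb R^r$. By the Wick formula,
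$$\operatorname{haf}C=\mathbf E\prod_i\bigl(\lambda_iZ_i(1)+(Wg)_i\bigr).$$
Applying Lemma 5.1 conditionally on $g$, we get
$$|\operatorname{haf}C|\le\mathbf E\prod_i\bigl(1+|K_{ii}|+|(Wg)_i|^2\bigr)^{1/2}\le e^{2r}\,\mathbf E\,e^{|g|^2/4}=e^{2r}2^{r/2}\le e^{3r}.\qquad∎$$

## 6. The algorithm

Theorem 1.9 reduces the problem to matrices $M+E$ with logarithmic $\sigma(E)$, but $\|E\|$ can be as large as 2. We treat the few large singular values of $E$ by analytic continuation, using a change of variable from the interpolation method, cf. Section 2.2 of [Ba16]. Here we need only a bound on the function, and not a zero-free region.

Let $\Omega\subset\mathbb C$ be the open $1/8$-neighborhood of $[0,1]$.

**(6.1) Lemma.** *Let $f$ be holomorphic in $\Omega$ with $|f|\le L$, where $L\ge2$, and let $0<\epsilon<1$. Then $f(1)$ can be computed within $\epsilon$, in time polynomial in $L/\epsilon$, from the values of $f$ at $O(\ln(L/\epsilon))$ prescribed points of the disc $|t|\le1/24$, each given within an error $(\epsilon/L)^{O(1)}$.*

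*Proof.* We take a conformal map of the unit disc onto $\Omega$ that fixes 0, rescale its argument, and approximate it by a polynomial. This yields a polynomial $\phi$ with coefficients in $\mathbb Q(\sqrt{-1})$ and a number $\beta>1$ such that $\phi(0)=0$, $\phi(1)=1$, and $\phi(z)\in\Omega$ for $|z|\le\beta$. Let us choose a rational $0<\theta<1$ such that $|\phi(z)|\le1/48$ for $|z|\le\theta$. The data $\phi,\beta,\theta$ are fixed once and for all.

We write $f(\phi(z))=\sum_kb_kz^k$, so that $f(1)=\sum_kb_k$ and $|b_k|\le L\beta^{-k}$. Let $z_1,\dots,z_p$ be the roots of $z^p=\theta^p$. Then
$$\sum_{j=0}^{p-1}\frac1p\sum_{l=1}^pf(\phi(z_l))\,z_l^{-j}=\sum_{k\ge0}b_k\,\theta^{\,p\lfloor k/p\rfloor}.$$
This differs from $f(1)$ by at most $\sum_{k\ge p}L\beta^{-k}$, which is below $\epsilon/2$ for some $p=O(\ln(L/\epsilon))$. Errors in the values of $f$ are multiplied by at most $p\theta^{-p}=(L/\epsilon)^{O(1)}$. Since $|f'(t)|=O(L)$ for $|t|\le1/24$, the points $\phi(z_l)$ can be rounded to $O(\ln(L/\epsilon))$ bits. ∎

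*Proof of Theorem 1.4.* We may assume that $A\ne0$. Dividing $A$ by a rational number between $\|A\|$ and $(1+1/n)\|A\|$, and replacing $\epsilon$ by $\epsilon/3$, we reduce to computing $\operatorname{haf}A$ within $\epsilon$ when $\|A\|\le1$. Let $\kappa=1+\ln\epsilon^{-1}$. All implied constants below are absolute.

*Step 1: large defect.* We compute $d(A)$ within an error of 1. If the result exceeds $1+\kappa/c$, we output 0, which is correct by Theorem 1.9. Otherwise, $d(A)=O(\kappa)$.

*Step 2: finding the matching.* Every row of $A$ has length at most 1, so it has at most one entry of absolute value greater than $3/4$. Such entries form a partial matching, which we complete arbitrarily to a perfect matching. After renumbering, its pairs are $\{i,i'\}$. A row without such an entry contributes at least $1/4$ to $d(A)$, and therefore
$$\sum_{i=1}^{2n}\bigl(1-|a_{ii'}|\bigr)\le4d(A).$$

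For $i=1,\dots,n$, we multiply the $i$-th row and column by a rational point of the unit circle, chosen so that $a_{ii'}$ comes within $1/n$ of $|a_{ii'}|$. This preserves the norm and multiplies the hafnian by a known number of absolute value 1. Let $E=A-M$. Then $\|E\|\le2$ and
$$\|E\|_F^2=\|A\|_F^2+2n-2\sum_{i=1}^{2n}\operatorname{Re}a_{ii'}\le2\sum_{i=1}^{2n}|1-a_{ii'}|\le8d(A)+4 .$$
Hence $\sigma(E)=O(\kappa)$.

*Step 3: separating the large singular values.* Only $O(\kappa)$ singular values of $E$ exceed $1/32$. We truncate an approximate singular value decomposition, round its factors to rational matrices, and symmetrize their product. In polynomial time this gives symmetric matrices $E_0,E_1$ such that
$$E=E_0+E_1,\qquad\|E_0\|\le\tfrac18,\qquad\|E_1\|\le3,\qquad r=\operatorname{rank}E_1=O(\kappa).$$
Let
$$C(t)=M+E_0+tE_1\quad\text{and}\quad f(t)=\operatorname{haf}C(t),$$
so that $f(1)=\operatorname{haf}A$.

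*Step 4: continuation.* Given $t\in\Omega$, let us choose $\tau\in[0,1]$ with $|t-\tau|<1/8$. Then
$$C(t)=\bigl((1-\tau)M+\tau A\bigr)+(1-\tau)E_0+(t-\tau)E_1,$$
so $\|C(t)\|\le1+\frac18+\frac38=\frac32$. Moreover, $C(t)-A=(t-1)E_1$ has rank at most $r$. By Lemma 5.2, $|f|\le e^{3r}=e^{O(\kappa)}$ in $\Omega$.

By Lemma 6.1, it remains to compute $f(t)$ within $e^{-O(\kappa)}$ at $O(\kappa)$ points with $|t|\le1/24$. At such a point, $\|E_0+tE_1\|\le1/4$. The matrix $E_0+tE_1$ differs from $E$ by a matrix of rank $O(\kappa)$ and norm $O(1)$, so $\sigma(E_0+tE_1)=O(\kappa)$. Proposition 4.2 now computes each required value in time polynomial in $n$ and $e^\kappa=e/\epsilon$. ∎

*Proof of Corollary 1.11.* We delete the rows with $r_i=0$. Let $\alpha$ be the required amplitude, and let $v=\prod_i(r_i!/r_i^{r_i})^{1/2}$.

As observed in [AH14], $|\alpha|\le v$. Indeed, $\operatorname{per}U_r/\prod_ir_i!$ is the coefficient of $\prod_ix_i^{r_i}$ in $\prod_j\sum_iu_{ij}x_i$. On the torus $|x_i|=\sqrt{r_i}$, this product has absolute value at most 1 by the inequality between the arithmetic and geometric means, and Cauchy's estimate gives the claim.

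If $v\le\epsilon$, we output 0. Otherwise, let $A$ be obtained from $U_r$ by dividing each copy of the $i$-th row by $\sqrt{r_i}$. Then $A^*A=U^*U$, so $\|A\|\le1$, and $\alpha=v^{-1}\operatorname{per}A$. We apply Theorem 1.2 with accuracy $\epsilon^2/2$. ∎
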